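\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathcal E}
\newcommand{\Nat}{\mathbb N}
\newcommand{\s}{\sigma}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\conc}{{}^\frown}
\newcommand{\Stop}{\textup{\texttt{stop}}}
\newcommand{\Pass}{\textup{\texttt{pass}}}

\begin{document}

\title[The double jump classifies relativised lattices]{The double jump classifies the relativised lattices of computably enumerable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\E^X$ be the lattice of sets computably enumerable (c.e.) in~$X$. An old problem, studied by Lachlan, Feiner and Hammond, is to determine when $\E^X\cong\E^Y$. Hammond showed that $X'\equiv_T Y'$ is sufficient. We solve the problem: $\E^X\cong\E^Y$ if and only if $X''\equiv_T Y''$. In particular, $\E^X$ is isomorphic to the lattice of c.e.\ sets exactly when $X$ is low$_2$.
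\end{abstract}

\maketitle

\section{Introduction}

Post \cite{Post} drew attention to the lattice $\E$ of computably enumerable sets under inclusion, and much work since then has asked how much this algebraic object knows about computation. One can ask this about a single element: what does the position of a set in $\E$ say about its Turing degree? One can also ask it about the whole lattice. For $X\subseteq\Nat$, let $\E^X$ be the lattice of $X$-c.e.\ sets, and let $(\E^X)^*$ be its quotient by equality up to finite difference, which we denote by~$=^*$. What does $\E^X$ remember about~$X$?

The familiar theorems on splittings, maximal sets and major subsets all relativise, so one might suspect that it remembers nothing. Lachlan \cite{Lachlan} showed otherwise. Using the Boolean algebras that arise as lattices of supersets modulo finite sets, he found an $X$ with $\E^X\not\cong\E$. Feiner \cite{Feiner} improved this to $\E^{X'}\not\cong\E^X$ for every~$X$. Hammond \cite{Ham93} obtained further non-isomorphism results, and asked for the relation between the degree of $X$ and the isomorphism type of $\E^X$.

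\begin{problem}\label{prob}
For which sets $X$ and $Y$ is $\E^X\cong\E^Y$?
\end{problem}

Harrington and Nies \cite{HN} separated such lattices by coding models of arithmetic into them. For example, the lattices of $\Sigma_p$ sets and of $\Sigma_q$ sets are not elementarily equivalent when $p\ne q$; see also \cite{Nies}. In the positive direction, the strongest result known to us is again due to Hammond \cite{Ham97}. Call an isomorphism from $(\E^X)^*$ to $(\E^Y)^*$ \emph{effective} if it and its inverse are given by computable functions on indices. He proved that an effective isomorphism exists if and only if $X'\equiv_T Y'$, and deduced that $X'\equiv_T Y'$ implies $\E^X\cong\E^Y$.

We show that for arbitrary isomorphisms the dividing line is one jump higher.

\begin{theorem}\label{thm:main}
The following are equivalent for all $X,Y\subseteq\Nat$.
\begin{enumerate}[label=\textup{(\arabic*)}]
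\item $X''\equiv_T Y''$.
\item $\E^X\cong\E^Y$.
\item $(\E^X)^*\cong(\E^Y)^*$.
\item $\E^X$ and $\E^Y$ realise the same first-order types in six variables.
\end{enumerate}
\end{theorem}

A set $X$ is low$_2$ if $X''\equiv_T\emptyset''$. We do not require it to be c.e., or even $\Delta_2$.

\begin{corollary}\label{cor:low2}
$\E^X\cong\E$ if and only if $X$ is low$_2$. More generally, for $n\ge1$, $\E^X$ is isomorphic to the lattice of $\Sigma_n$ sets if and only if $X''\equiv_T\emptyset^{(n+1)}$.
\end{corollary}

By Hammond's theorem, if $X$ is low$_2$ and not low, then $(\E^X)^*$ and $\E^*$ are isomorphic but not effectively isomorphic.

Let us describe the obstacle to proving that (1) implies (2). Non-effective maps between lattices of c.e.\ sets are usually built by the $\Delta_3$ method of Harrington and Soare \cite{HS} and Cholak \cite{Cholak}. There, one construction watches two copies of $\Nat$, and reacts in each to what it sees in the other. In our situation the sets on one side must be enumerated by $X$ alone, and those on the other by $Y$ alone. Neither oracle can watch the other, and if $X'$ and $Y'$ are incomparable, neither can even approximate the other's enumerations in the limit.

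The way forward comes from the proof, by Cholak, Downey and Greenberg \cite{CDG}, that coinfinite low$_2$ c.e.\ sets have atomless hyperhypersimple supersets. They run a pinball machine on the answers to questions which the machine has no means of observing. These are $\Pi_2(A)$ questions about its own behaviour, where $A$ is low$_2$. The answers are $\Delta_3$, so an infinitely branching tree can guess them together with witnesses, and the recursion theorem closes the circle. A correct guess says that suitable numbers exist, but does not deliver them. So their splitting nodes also hold numbers back until a supply has been certified for every label at once.

We use both ideas, with two machines, one computable in $X$ and the other in~$Y$. Each guesses the $\Pi_2$ facts about the other, and each admits numbers to a node only as fast as it certifies, on its own side, a supply for every state that the node may need. In \cite{CDG} certification uses a dominating function, because numbers may later disappear into~$A$. Here nothing disappears, and counting suffices. The new point is that the machines need no synchronisation at all. They share only one sequence of finite objects, computable in the common double jump. The content of these objects is adapted from the lists of well-visited and non-well-resided states, and the consistency conditions, of \cite{HS}. The use of covering goes back to Soare \cite{Soare74}.

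For the converse we determine exactly which sets a certain family of formulas can code.

\begin{theorem}\label{thm:coding}
There is a computable sequence of formulas $\varphi_n(u_0,\dots,u_5)$ in the language of lattices such that for every $X$, the sets
\[
\{n : \E^X\models\varphi_n(\bar U)\},\qquad \bar U\in(\E^X)^6,
\]
are exactly the $\Sigma_3(X)$ sets. The same holds for $(\E^X)^*$.
\end{theorem}

Coding at the $\Sigma_3$ level by an infinite family of definable patterns is the idea of Cholak and Harrington \cite{CH00,CH02}, who used it to define the double jump of c.e.\ sets in~$\E$. It may be possible to extract a version of Theorem~\ref{thm:coding} by relativising their work. We give a short direct proof, based on Harrington's definition of the creative sets in~$\E$ (see \cite[Section XV.1]{Soare}).

Theorem~\ref{thm:main} does not classify the lattices up to elementary equivalence, since our coding uses infinitely many formulas about one tuple. We do not know whether $\E^X\equiv\E$ implies that $X$ is low$_2$.

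\section{Isomorphic lattices}\label{sec:iso}

In this section we prove that (1) implies (2) and (3), in the following form.

\begin{theorem}\label{thm:iso}
If $X_0''\equiv_T X_1''$, then there is a permutation $p$ of $\Nat$ such that $W\mapsto p(W)$ is an isomorphism from $\E^{X_0}$ onto $\E^{X_1}$. The induced isomorphism modulo finite sets, and its inverse, are $X_0''$-computable on indices.
\end{theorem}

\subsection{Discussion}

Let $Z=X_0''$. There are two \emph{sides} $i=0,1$, each with its own copy of $\Nat$, whose elements are called \emph{balls}. Let $(W^i_e)$ be the standard list of $X_i$-c.e.\ sets.

\subsubsection{The requirements}

On side $i$ we produce a sequence $(S^i_k)_{k\in\Nat}$ of $X_i$-c.e.\ sets with $S^i_{2e+i}=W^i_e$. We say that coordinate $k$ is \emph{given} on side $i$ if $k\equiv i\pmod 2$, and is \emph{built} on side $i$ otherwise. The \emph{final $n$-state} of a ball $x$ on side $i$ is the string $\s\in\{0,1\}^n$ such that $\s(k)=1$ if and only if $x\in S^i_k$. We must meet the following for every $n$ and every $\s\in\{0,1\}^n$:
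\begin{equation}\label{eq:req}
\parbox{0.78\textwidth}{Infinitely many balls have final $n$-state $\s$ on side $0$ if and only if infinitely many do on side $1$.}
\end{equation}

The sides take turns reporting on their own behaviour. \emph{Level} $m\ge1$ is reported by side $(m-1)\bmod2$, the side on which the last coordinate of an $m$-state is given. The report has two parts. The first is a set $M_m$ of states which the reporting side can reach with infinitely many balls. Both sides will keep almost all balls within~$M_m$. The second is the set $F_m$ of states in which no ball $x\ge m$ ends up on the reporting side. The other side must move its balls out of these states.

The danger is that a side is told to leave a state, but cannot do so within~$M_m$. To exclude this, we let \emph{test nodes} try to refute any report which makes such a demand. As the actual reports are true, none of them can be refuted.

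\subsection{Setup}

\subsubsection{Plans}

For binary strings of equal length, write $\s\le_i\tau$ if $\s(k)\le\tau(k)$ for all $k$, with equality whenever $k$ is given on side~$i$. Write $\s<_i\tau$ if in addition $\s\ne\tau$. On side $i$, our enumerations increase a state in the ordering $\le_i$, and enumerations into the given sets increase it in the ordering~$\le_{1-i}$.

\begin{definition}\label{def:plan}
A \emph{plan} of length $n$ is a sequence $\pi=(M_m,F_m)_{1\le m\le n}$ with $M_m,F_m\subseteq\{0,1\}^m$, satisfying the following for $1\le m\le n$. Here $M_0$ contains just the empty string.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item\label{P1} $M_{m-1}=\{\tau\rest(m-1):\tau\in M_m\}$.
\item\label{P2} If side $i$ reports level $m$, $\s\in M_m$, $\s\le_i\tau$, and $\tau\rest(m-1)\in M_{m-1}$, then $\tau\in M_m$.
\end{enumerate}
A string $\s$ of length at most $n$ is \emph{charged to side $j$} if $\s\rest m\in F_m$ for some $m$ with $1\le m\le|\s|$, and the least such $m$ is reported by side $1-j$. A string $\s\in M_m$ is \emph{stuck} if it is charged to some side $j$ and there is no $\tau\in M_m$ with $\s<_j\tau$. The plan is \emph{sound} if no string is stuck.
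\end{definition}

\begin{lemma}\label{lem:stuck}
Suppose that a plan of length $k+1$ extends a sound plan of length $k$, and that side $i$ reports level $k+1$. Then every stuck string has length $k+1$ and is charged to side $1-i$.
\end{lemma}

\begin{proof}
Shorter strings are not stuck, by assumption. Suppose that $\s\in M_{k+1}$ is charged to side~$i$. The level responsible is reported by side $1-i$, so it is at most~$k$, and $\s\rest k$ is also charged to side~$i$. Take $\rho\in M_k$ with $\s\rest k<_i\rho$. Then $\s<_i\rho\conc\s(k)$, and the latter string is in $M_{k+1}$ by~\ref{P2}.
\end{proof}

\subsubsection{$\Delta_3$ guessing}

The construction depends on a parameter $a$, to be chosen later. We identify plans with their codes. For each $i$, the relation ``$\Phi^Z_a(|\pi|)$ converges and equals $\pi$'' is c.e.\ in $X_i''$, and so is $\Sigma_3(X_i)$. Hence there are sets $H^i(a,\pi,w)$, uniformly $X_i$-c.e.\ in all three arguments, such that
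\begin{equation}\label{eq:guess}
\Phi_a^Z(|\pi|)=\pi\iff H^i(a,\pi,w)\text{ is infinite for some }w.
\end{equation}

We now fix $i$ and describe the machine on side~$i$.

\subsubsection{The tree}

Nodes are finite sequences of pairs $(\pi,w)$. If the last entry of $\gamma$ is $(\pi,w)$, we write $\pi_\gamma=\pi$ and $H(\gamma)=H^i(a,\pi,w)$. The root carries the empty plan. The \emph{level} $n(\gamma)$ is the length of $\pi_\gamma$, and $M(\gamma)$ is the set $M_{n(\gamma)}$ of that plan.

The root is a \emph{main node}. Let $\beta$ be a main node of level $k$, and let $m$ be the least number greater than $k$ with $m\equiv i\pmod2$. The children of $\beta$ are the sequences $\beta\conc(\pi,w)$, where $w\in\Nat$ and $\pi$ is a plan extending $\pi_\beta$, of the following two kinds.
\begin{itemize}
\item The plan $\pi$ is sound and has length $m$. Such a child is a \emph{main node}.
\item We have $m=k+2$, and $\pi$ is unsound and has length $k+1$. Such a child is a \emph{test node}, and has no children.
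\end{itemize}
Thus $m=k+2$, unless $i=1$ and $\beta$ is the root, in which case $m=1$. When $m=k+2$, side $i$ reports level $k+1$. For each test node $\theta$, let $\tau_\theta$ be the lexicographically least stuck string of $\pi_\theta$. By Lemma~\ref{lem:stuck}, it lies in $M(\theta)$ and is charged to side $1-i$.

Let $\gamma^-$ denote the parent of $\gamma$, and $\#\gamma$ its numerical code. Siblings are ordered from left to right by their codes. We write $\delta<\gamma$ if $\delta$ lies to the left of $\gamma$ or properly extends it; this is the Kleene--Brouwer ordering. A ball is \emph{under} $\gamma$ if it sits at a node $\delta\succeq\gamma$.

The root is \emph{true}. If a true node has a child $\gamma$ with $H(\gamma)$ infinite, then the leftmost such child is true. For the moment, the true path may be finite.

\subsubsection{States and covering}

Each main node $\delta$ other than the root enumerates a set $S_\delta$, its version of the built coordinate $n(\delta)-1$. The \emph{$n$-state of $x$ along $\gamma$ at stage $s$} is read from the given sets and the sets $S_\delta$ for $\delta\preceq\gamma$, as they are at the beginning of stage~$s$. This makes sense when $n\le n(\gamma)$, and also when $n=n(\gamma)+1$ and coordinate $n(\gamma)$ is given. If $n$ is not mentioned, it is~$n(\gamma)$.

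\begin{definition}
A ball is \emph{valid} for $\gamma$ if its state along $\gamma$ is in $M(\gamma)$. A ball $x$ \emph{covers} $\tau$ along $\gamma$ at stage $s$ if $x\le s$ and its $|\tau|$-state $\s$ along $\gamma$ at stage $s$ satisfies $\s\le_i\tau$. It \emph{covers} $\tau$ along $\gamma$ if it does so at some stage.
\end{definition}

Neither notion refers to the position of the ball on the tree.

\subsubsection{Certification}

We define counters $\ell_s(\gamma)$. For the root, $\ell_s=s$. For any other node, $\ell_s(\gamma)$ is the least of the following numbers:
\begin{itemize}
\item $\ell_s(\gamma^-)$;
\item the number of elements enumerated into $H(\gamma)$ by stage $s$;
\item if $\gamma$ is a main node, for each $\tau\in M(\gamma)$, the number of balls which have covered $\tau$ along $\gamma$ at a stage $t\le s$.
\end{itemize}
All these numbers are nondecreasing in~$s$. We write $\ell(\gamma)$ for the sequence $(\ell_s(\gamma))_s$. The third clause prevents $\gamma$ from putting into $S_\gamma$ all the balls that could have been used to reach some state outside~$S_\gamma$.

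\subsection{Construction}

All built sets start empty. At stage $s$, put ball $s$ at the root. Then treat the balls $x\le s$ in turn. If $x$ sits at $\gamma$, carry out the first of the following rules that applies, if any.

\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{R1} There is a test node $\theta<\gamma$ such that $n(\theta)\le x$, the ball $x$ covers $\tau_\theta$ along $\theta$ at stage $s$, and
\[
\#\theta+(\text{the number of balls moved to $\theta$ so far})<\ell_s(\theta).
\]
Move $x$ to the $<$-least such $\theta$. Enumerate $x$ into sets $S_\delta$, $\delta\prec\theta$, so that its state along $\theta$ becomes $\tau_\theta$.

\item\label{R2} There is a main node $\delta<\gamma$ such that $\delta^-\preceq\gamma$, $\#\delta\le s$, $n(\delta)\le x<\ell_s(\delta)$, and the $(n(\delta)-1)$-state of $x$ along $\delta$ has an extension in $M(\delta)$. Move $x$ to the $<$-least such~$\delta$. If $x$ is not valid for $\delta$, enumerate it into $S_\delta$.

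\item\label{R3} For the longest main node $\delta\preceq\gamma$ for which $x$ is valid, the state $\s$ of $x$ along $\delta$ is charged to side $i$ in $\pi_\delta$. Since $\pi_\delta$ is sound, there is a $\tau\in M(\delta)$ with $\s<_i\tau$. Take the first one, and enumerate $x$ into built sets along $\delta$ so that its state along $\delta$ becomes~$\tau$.
\end{enumerate}

Balls only move to $<$-smaller nodes, and only balls under $\delta$ are enumerated into~$S_\delta$. So in \ref{R2}, $x$ has never been under $\delta$ and is not yet in $S_\delta$. Hence it is valid for $\delta$ once the rule has been carried out. For every $a$ the construction runs through all stages, and it is $X_i$-computable uniformly in~$a$.

\subsubsection{The reports}

Using both machines, we define a finite or infinite sequence of plans $\pi_0,\pi_1,\dots$. Let $\pi_0$ be empty. Suppose that $\pi_k$ is defined. If it is unsound, the sequence ends. Otherwise let $i=k\bmod2$, and search for a true main node $\beta$ of level $k$ on side~$i$. If one is found, let
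\begin{align*}
M_{k+1}&=\{\tau:\tau\rest k\in M_k\text{ and infinitely many balls cover $\tau$ along }\beta\},\\
F_{k+1}&=\{\tau:\text{no ball $x\ge k+1$ has final $(k+1)$-state $\tau$ along }\beta\},
\end{align*}
where $\tau$ ranges over $\{0,1\}^{k+1}$. If appending this pair to $\pi_k$ gives a plan, that plan is $\pi_{k+1}$. In all other cases the sequence ends.

Membership in these two sets, and the questions ``is $H(\gamma)$ infinite?'' used to follow the true path, are $\Pi_2(X_i)$ uniformly in~$a$. So $Z$ answers them, and $k\mapsto\pi_k$ is partial $Z$-computable uniformly in~$a$. By the recursion theorem, fix $a$ such that $\Phi^Z_a$ is this partial function.

By \eqref{eq:guess}, if $H(\gamma)$ is infinite then $\pi_{n(\gamma)}$ is defined and equals $\pi_\gamma$. In particular, true nodes carry the actual reports. From now on, $M_m$ and $F_m$ refer to these reports.

\subsection{Verification}

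Lemmas \ref{lem:settle}--\ref{lem:flow} concern an arbitrary side~$i$.

\subsubsection{Ball movement}

\begin{lemma}\label{lem:settle}
Rules are applied to each ball only finitely often.
\end{lemma}

\begin{proof}
The ball $x$ visits only nodes of level at most~$x$. These form a tree of bounded height, which is well-ordered by $<$. So $x$ eventually stops moving. After that, each use of \ref{R3} puts $x$ into a new one of finitely many sets.
\end{proof}

\begin{lemma}\label{lem:left}
If $\ell(\gamma)$ is bounded, then only finitely many balls are ever under~$\gamma$. If $\gamma$ is true, then only finitely many balls ever sit to the left of~$\gamma$.
\end{lemma}

\begin{proof}
Let $L$ bound $\ell(\gamma)$, so $\gamma$ is not the root. A ball $x$ first comes under $\gamma$ either by \ref{R2} with $\delta=\gamma$, or by \ref{R1} with $\theta\succeq\gamma$. In the first case $x<L$. In the second, $L$ also bounds $\ell(\theta)$, so $\#\theta<L$ and $\theta$ receives at most $L$ balls.

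Every node to the left of a true node $\gamma$ extends a left sibling $\eta$ of a node $\delta\preceq\gamma$. There are finitely many such $\eta$. For each of them $H(\eta)$ is finite, and so $\ell(\eta)$ is bounded.
\end{proof}

\subsubsection{The true path}

\begin{lemma}\label{lem:supply}
If $\gamma$ is true then $\ell(\gamma)$ is unbounded. Hence, if $\gamma$ is a true main node, every $\tau\in M(\gamma)$ is covered along $\gamma$ by infinitely many balls.
\end{lemma}

\begin{proof}
Both statements are clear for the root. Let $\gamma$ be another true node. Then $H(\gamma)$ is infinite, and by induction $\ell(\gamma^-)$ is unbounded. This suffices if $\gamma$ is a test node.

Suppose that $\gamma$ is a main node of level $m$, and that $\ell(\gamma)$ is bounded. By Lemma~\ref{lem:left}, $S_\gamma$ is finite. Let $\tau\in M_m$. Infinitely many balls cover $\tau\rest(m-1)$ along $\gamma^-$. This is trivial if $m=1$. If $m>1$, it holds because $\tau\rest(m-1)\in M_{m-1}$, and $\gamma^-$ is the node used to define $M_{m-1}$. Each of these balls that is outside $S_\gamma$ covers $\tau$ along~$\gamma$. So all the numbers in the definition of $\ell_s(\gamma)$ tend to infinity, a contradiction.
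\end{proof}

When no node is mentioned, states and covering are now taken along the true path. Suppose that $\pi_n$ is defined, and that the true path of side $i$ is long enough for $n$-states to make sense. Call a ball \emph{$n$-exceptional} if, for some level $m\le n$ reported by side $i$, it covers a string $\tau\in\{0,1\}^m\setminus M_m$ with $\tau\rest(m-1)\in M_{m-1}$. By the definition of $M_m$, there are only finitely many $n$-exceptional balls.

\begin{lemma}\label{lem:given}
Suppose that $x$ is not $n$-exceptional, and has $n$-state $\tau$ at a stage $s\ge x$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If side $i$ reports level $m\le n$ and $\tau\rest(m-1)\in M_{m-1}$, then $\tau\rest m\in M_m$.
\item If $\s\le_{1-i}\tau$ for some $\s\in M_n$, then $\tau\in M_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $x$ covers $\tau\rest m$. For (b), we show that $\tau\rest m\in M_m$ by induction on $m\le n$. If side $i$ reports level $m$, use~(a). If side $1-i$ does, apply \ref{P2} to $\s\rest m\le_{1-i}\tau\rest m$.
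\end{proof}

Between our treatment of $x$ at one stage and the beginning of the next, only its given coordinates can change. By (b), such changes never take the state of a non-exceptional ball out of~$M_n$.

\begin{lemma}\label{lem:flow}
Let $\delta$ be a true main node. For all but finitely many $x$, at all sufficiently late stages $x$ is under $\delta$ and valid for~$\delta$.
\end{lemma}

\begin{proof}
This is clear for the root. Let $\delta$ have level $m>0$, and assume the lemma for~$\delta^-$. Consider a ball $x\ge m$ which satisfies the conclusion for $\delta^-$, is not $m$-exceptional, and never sits to the left of~$\delta$. This excludes only finitely many balls.

Suppose that $x$ is never under~$\delta$. Then it settles at a node $\gamma\succeq\delta^-$ with $\delta<\gamma$. At late stages its $(m-1)$-state is in $M_{m-1}$. This is trivial if $m=1$, and otherwise follows from validity for $\delta^-$ and Lemma~\ref{lem:given}(a). By \ref{P1} and Lemma~\ref{lem:supply}, $\delta$ satisfies the conditions of \ref{R2} for $x$ at all late stages. So $x$ moves again, a contradiction.

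Thus $x$ comes under $\delta$, and it stays there, since it could only leave to the left. It arrives by \ref{R2} for $\delta$, or by \ref{R1} for some $\theta\succ\delta$. Either way its $m$-state is then in $M_m$; in the second case this is because $\tau_\theta\in M(\theta)$ and $\pi_\theta$ extends $\pi_m$.

We check that the $m$-state stays in~$M_m$. Changes in given coordinates are handled by Lemma~\ref{lem:given}(b). A later use of \ref{R1} is again for some $\theta\succ\delta$. A later use of \ref{R2} does not change the $m$-state. Finally, as $x$ is valid for $\delta$, a use of \ref{R3} is for a main node $\eta\succeq\delta$, and produces a state in $M(\eta)$. Its first $m$ bits form an element of $M_m$.
\end{proof}

\subsubsection{Soundness}

We come to the central step.

\begin{proposition}\label{prop:sound}
Every $\pi_k$ is defined and sound. On each side, the true path is infinite and consists of main nodes.
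\end{proposition}

\begin{proof}
The plan $\pi_0$ is sound. Suppose that $\pi_k$ is defined and sound. On either side, consider a true main node whose main children have level $m\le k$. By \eqref{eq:guess}, it has a main child $\gamma$ with $\pi_\gamma=\pi_m$ and $H(\gamma)$ infinite. As $\pi_{m-1}$ is sound, it has no test child $\theta$ with $H(\theta)$ infinite. So it has a true main child. Hence the second statement will follow from the first, and on side $i=k\bmod2$ there is a true main node $\beta$ of level~$k$.

The set $M_{k+1}$ satisfies \ref{P2}, because a ball that covers $\s$ also covers every $\tau\ge_i\s$. By Lemma~\ref{lem:supply}, each $\s\in M_k$ is covered by infinitely many balls, and each of them covers $\s\conc0$ or $\s\conc1$. This gives \ref{P1}. So $\pi_{k+1}$ is defined.

Suppose that it is unsound. Then $\pi_{k+2}$ is undefined, and by \eqref{eq:guess}, $\beta$ has a true child $\theta$ which is a test node with plan $\pi_{k+1}$. Let $\tau=\tau_\theta$.

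We claim that infinitely many balls are moved to~$\theta$. If not, then by Lemma~\ref{lem:supply} the inequality in \ref{R1} holds for $\theta$ from some stage $s_0$ on. Since $\tau\in M_{k+1}$, there is a ball $x\ge\max\{s_0,k+1\}$ which covers $\tau$ at some stage $s\ge x$, and which never sits at $\theta$ or to its left. As $\theta$ is a leaf, $x$ sits at stage $s$ at a node $\gamma>\theta$. So \ref{R1} moves $x$ to $\theta$ or to its left, a contradiction.

Hence some ball $x\ge k+1$ which is not $(k+1)$-exceptional is moved to $\theta$ and stays there. On arrival, it is put into state~$\tau$. Recall that $\tau$ is charged to side $1-i$, so $\tau\rest k$ is not charged to side~$i$. While $x$ is in state $\tau$ it is valid for $\beta$, and so \ref{R3} does not apply to it.

On the other hand, $\tau\rest m\in F_m$ for some level $m\le k+1$ reported by side~$i$. Since $x\ge m$, the final state of $x$ is not~$\tau$. The first change in its state must therefore be in given coordinates, and leads to a state $\tau'$ with $\tau<_{1-i}\tau'$. By Lemma~\ref{lem:given}(b), $\tau'\in M_{k+1}$. This contradicts the fact that $\tau$ is stuck.
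\end{proof}

\subsubsection{The isomorphism}

For a coordinate $k$ built on side $i$, let $S^i_k=S_\delta$, where $\delta$ is the true node of level $k+1$ on that side. This set is $X_i$-c.e., and $Z$ computes an index for it from~$k$.

\begin{lemma}\label{lem:empty}
For every $m\ge1$, on each side only finitely many balls have their final $m$-state in $F_m$.
\end{lemma}

\begin{proof}
On side $i$, take a true node $\delta$ of level at least~$m$. Let $x\ge m$ satisfy the conclusion of Lemma~\ref{lem:flow} for $\delta$, and suppose that its final $m$-state $\s$ is in~$F_m$. Let $m'$ be least with $\s\rest m'\in F_{m'}$. As $x\ge m'$, side $i$ did not report level~$m'$. So $\s$ is charged to side~$i$.

At any late stage, let $\eta$ be the longest main node for which $x$ is valid and which $x$ is under. Then $\eta\succeq\delta$, so $\pi_\eta$ extends $\pi_m$. The state of $x$ along $\eta$ extends $\s$, and is therefore charged to side $i$ in $\pi_\eta$. Thus some rule is applied to $x$ at every late stage, contrary to Lemma~\ref{lem:settle}.
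\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Suppose that on side $i$ only finitely many balls have final $n$-state~$\s$. Take a level $m>n$ which is reported by side $i$ and is greater than all of these balls. Every extension of $\s$ of length $m$ is in~$F_m$. By Lemma~\ref{lem:empty}, only finitely many balls have final $n$-state $\s$ on side $1-i$. This proves~\eqref{eq:req}.

We define $p$ by the usual back-and-forth argument, as in \cite{Soare74}. Alternating between the sides, take the least unmatched ball $x$, and the greatest $n\le x$ such that infinitely many balls on its side share its final $n$-state. By \eqref{eq:req}, we can match $x$ with an unmatched ball on the other side that has the same final $n$-state.

Fix $k$. For all but finitely many balls $x$ on either side, the number $n$ above exceeds~$k$. Hence $p(S^0_k)=^*S^1_k$. The sequence $(S^i_k)_k$ lists exactly the $X_i$-c.e.\ sets, so $W$ is $X_0$-c.e.\ if and only if $p(W)$ is $X_1$-c.e. The statement about indices follows from $p(W^0_e)=^*S^1_{2e}$ and $p^{-1}(W^1_e)=^*S^0_{2e+1}$.
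\end{proof}

\section{Non-isomorphic lattices}\label{sec:noniso}

We turn to Theorem~\ref{thm:coding}. Fix an oracle~$X$. Until the final proof of this section, ``computable'', ``c.e.'' and ``$\Sigma_3$'' are all relative to~$X$. The formulas that we write down do not depend on~$X$.

\subsection{Discussion}

We think of six sets $\bar U$ as assigning colours to balls. The formula $\varphi_n(\bar U)$ will say that, on a large enough supply of balls, the colours are produced by plays of a finite game $G_n$ against any challenger we care to name. Two things are needed. First, this property must be both definable and $\Sigma_3$. Second, the games must be independent, so that the ability to play $G_n$ is of no help in playing $G_m$ when $m\ne n$. Our games are suggested by the alternating meets and joins which give infinitely many distinct elements of a finitely generated free lattice \cite{Whitman}, but we use no results about free lattices.

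\subsection{Setup}

\subsubsection{The formulas}

For a tuple of sets $\bar U$, let $\bar U(x)$ be the string that records which of them contain~$x$. Let $\Theta$ be a set of triples of binary strings, of three fixed lengths. For tuples $\bar U,\bar V,\bar T$ of these lengths, say that $x$ is \emph{$\Theta$-correct} for $(\bar U,\bar V,\bar T)$ if $(\bar U(x),\bar V(x),\bar T(x))\in\Theta$. Let $\varphi_\Theta(\bar U)$ say:
\begin{quote}
There is a $C$ such that for all $\bar V$ there are $R$ and $\bar T$ for which $R$ is complemented, $R\cap C$ is not complemented, and every $x\in R\cap C$ is $\Theta$-correct for $(\bar U,\bar V,\bar T)$.
\end{quote}
This is a first-order formula. The last clause says, for each triple outside $\Theta$, that the intersection of $R\cap C$ with the sets marked $1$ is contained in the union of the sets marked~$0$. The formula has the same truth value in $\E^X$ and in $(\E^X)^*$. Indeed, in both lattices ``complemented'' means computable, and finitely many incorrect balls can be removed from~$R$.

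Let $(\bar V_e)$ be the standard list of tuples of c.e.\ sets of the appropriate length. The next lemma adapts Harrington's argument for creative sets.

\begin{lemma}\label{lem:sigma3}
For a tuple $\bar U$ of c.e.\ sets, the following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\E^X\models\varphi_\Theta(\bar U)$.
\item There is a uniformly c.e.\ family $(R_e,\bar T_e)_{e\in\Nat}$ such that for all $e$, the set $R_e$ is infinite and every $x\in R_e$ is $\Theta$-correct for $(\bar U,\bar V_e,\bar T_e)$.
\end{enumerate}
Hence \textup{(a)} is a $\Sigma_3$ property of $\Theta$ and indices for~$\bar U$.
\end{lemma}

\begin{proof}
Assume (b). Computably choose pairwise distinct numbers $x_{e,j}\in R_e$, increasing in~$j$. Let $C=\{x_{e,j}:e\in\Nat,\ j\in X'\}$. For the tuple $\bar V_e$, take $\bar T=\bar T_e$ and $R=\{x_{e,j}:j\in\Nat\}$. Then $R$ is computable and $R\cap C$ is not. This gives~(a).

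Assume (a), with witness~$C$. Then $C$ is infinite; let $c_0,c_1,\dots$ be a computable one-one enumeration of it. Say that $d$ \emph{anticipates} $c_t$ if $c_t\in W^X_{d,t}$. We distribute elements of $C$ as in Friedberg's splitting theorem. At step $t$, find the least $\langle d,j\rangle\le t$, if any, such that $d$ anticipates $c_t$ and $x(d,j)$ is not yet defined, and set $x(d,j)=c_t$. This is a partial computable injection. Each pair is served at most once, so if $d$ anticipates infinitely many numbers, then $x(d,j)$ is defined for all~$j$.

Define a tuple $\bar V$ of c.e.\ subsets of the range of this injection by
\[
\bar V\bigl(x(d,\langle b,y\rangle)\bigr)=\bar V_b(y).
\]
Take $R$ and $\bar T$ for this tuple, and an index $d$ with $R=W^X_d$. Then $d$ anticipates infinitely many numbers. Otherwise, for almost all $x\in R$ we could decide whether $x\in C$ by waiting for $x$ to enter $W_d^X$, and $R\cap C$ would be computable. So $h(j)=x(d,j)$ is a total computable injection into $R\cap C$.

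By the recursion theorem with parameters, there is a computable function $b$ such that for all $e$ and $y$,
\[
\bar V_{b(e)}(y)=\bar V_e\bigl(h(\langle b(e),y\rangle)\bigr).
\]
Thus $\bar V$ and $\bar V_e$ agree on the infinite set $R_e=\{h(\langle b(e),y\rangle):y\in\Nat\}$. Taking $\bar T_e=\bar T$ gives~(b).

Finally, (b) asserts the existence of an index with a $\Pi_2$ property.
\end{proof}

\subsubsection{The games}

Let $z_n=2n+2$. The game $G_n$ has rounds $0,1,\dots,z_n$. \emph{Challenger} moves in the even rounds and \emph{Responder} in the odd rounds. A move is either $\Stop$ or $\Pass$, and $\Pass$ is not allowed in round~$z_n$. A play ends at the first $\Stop$. If this happens in round $j$, the play produces the \emph{colour}
\[
c_n(j)=\begin{cases}4&\text{if }j=0,\\ j\bmod4&\text{if }0<j<z_n,\\ 5&\text{if }j=z_n.\end{cases}
\]
Responder's colours are $1$ and $3$, and the other four are Challenger's.

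Suppose that we take part in two plays at once. We are Responder in a \emph{real} play of $G_n$, and Challenger in a \emph{trial} play of~$G_m$. The opponent makes his moves one at a time, whenever he likes, and may fail to move at all in either play.

\begin{lemma}\label{lem:game}
If $m\ne n$, we have a strategy, computable uniformly in $m$ and $n$, which always moves at once and ensures that if the trial play ends, then the real play does not produce the same colour.
\end{lemma}

\begin{proof}
Let $z=\min\{z_m,z_n\}$. Exactly one of $c_m(z)$ and $c_n(z)$ is $5$, and
\begin{equation}\label{eq:colours}
c_n(j)\ne c_m(j+2)\quad\text{for all even }j<z.
\end{equation}
To \emph{close} a play is to resolve to stop it at our next turn, if we get one. Suppose that both plays have just reached the same even round $j\le z$, as is the case initially.

If $j=z$, close both plays. The trial colour is $c_m(z)$. The real colour, if any, is $c_n(z)$ or one of Responder's.

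If $j<z$, pass in the trial play. The opponent is now to move in real round $j$ and trial round $j+1$. Consider his next move.
\begin{itemize}
\item He stops the trial play. Its colour is one of Responder's, and we always pass in the real play.
\item He passes in the trial play, or stops the real play. Close both plays. In the first case the trial colour is $c_m(j+2)$, and the real colour can only be $c_n(j)$ or one of Responder's. In the second case the real colour is $c_n(j)$, and the trial colour can only be $c_m(j+2)$ or one of Responder's. We win by~\eqref{eq:colours}.
\item He passes in the real play. We pass there too.
\end{itemize}
In the last case he is now to move in real round $j+2$ and trial round $j+1$. Again consider his next move.
\begin{itemize}
\item He stops the trial play. We always pass in the real play, as before.
\item He passes in the real play. Close both plays. The real colour is $(j+3)\bmod4$. The trial colour can only be $(j+1)\bmod4$ or one of Challenger's.
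\item He stops the real play, producing Challenger's colour $c=c_n(j+2)$. If $c_m(j+2)\ne c$, close the trial play. Otherwise $j+2<z$. We then pass in trial round $j+2$ and stop in trial round $j+4$, if these rounds are reached. By \eqref{eq:colours}, $c_m(j+4)\ne c$.
\item He passes in the trial play. Both plays have reached round $j+2$, and we repeat the procedure.\qedhere
\end{itemize}
\end{proof}

\subsubsection{Recording plays by sets}

A \emph{Challenger tuple} for $G_n$ has one set for each even round and each move allowed in that round. A \emph{Responder tuple} has the same for the odd rounds. Given a tuple of each kind, the \emph{entry} of $x$ in round $j$ is the set of moves whose sets for round $j$ contain~$x$. Given $\bar U=(U_0,\dots,U_5)$, say that $x$ \emph{has colour $c$} if it belongs to $U_c$ and to none of the other five sets.

\begin{definition}\label{def:correct}
Let $\bar V$ and $\bar T$ be Challenger and Responder tuples for $G_n$. Let $j$ be the first round in which the entry of $x$ is not $\{\Pass\}$. The ball $x$ is \emph{$n$-correct} for $(\bar U,\bar V,\bar T)$ if either
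\begin{itemize}
\item this entry is $\{\Stop\}$ and $x$ has colour $c_n(j)$; or
\item $j$ is even and this entry is not $\{\Stop\}$.
\end{itemize}
\end{definition}

The second clause excuses Responder when Challenger makes no move or two moves. The definition describes a finite relation $\Theta_n$, and we let $\varphi_n=\varphi_{\Theta_n}$. By Lemma~\ref{lem:sigma3}, $\{n:\E^X\models\varphi_n(\bar U)\}$ is always $\Sigma_3$. To prove Theorem~\ref{thm:coding}, it remains to realise a given $\Sigma_3$ set $J$ in this form.

We will conduct plays \emph{on a ball $x$} as follows. We make our own moves at once, and record them by enumerating $x$ into a tuple that we build. The opponent's moves are \emph{read} from a given tuple. When it is his turn, we wait until $x$ is seen in one of his sets for that round, and take the corresponding move, preferring $\Stop$ if both are seen. By induction on the rounds we have the following.

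\begin{lemma}\label{lem:read}
Suppose that a play on $x$ is conducted in this way and is never abandoned. Let $j$ be the first round in which the final entry of $x$ is not $\{\Pass\}$. Then the play reaches round~$j$. If round $j$ is ours, the entry is $\{\Stop\}$. If the entry is $\{\Stop\}$, the play ends in round~$j$.\qed
\end{lemma}

\subsection{Construction}

Fix uniformly c.e.\ sets $H(n,i)$ such that $n\in J$ if and only if some $H(n,i)$ is infinite. Partition $\Nat$ computably into infinite sets $I(n,i,e)$. Let $\bar V^n_e$ be the $e$th Challenger tuple for~$G_n$.

\subsubsection{The real plays}

A ball $x\in I(n,i,e)$ is \emph{activated} when more than $x$ numbers have entered $H(n,i)$. We then conduct the \emph{real play} of $G_n$ on~$x$. Challenger's moves are read from $\bar V^n_e$, and our moves as Responder are recorded in a tuple $\bar A_n$. If the play produces colour $c$, we enumerate $x$ into $U_c$. Nothing else enters~$\bar U$.

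The real play \emph{begins} when the move of round $0$ is read. Until then, the requirements below may \emph{cancel} it, so that it never begins, or may \emph{ask} to choose our moves. When the play begins, the requirement of least index that has asked is given permanent control of these moves. If none has asked, we stop at our first turn.

\subsubsection{The trial plays}

The requirements $Q_0,Q_1,\dots$ correspond to all pairs consisting of a number $m$ and a uniformly c.e.\ family $(R_e,\bar T_e)_e$, where each $\bar T_e$ is a Responder tuple for~$G_m$. The task of $Q_r$ is to ensure that if $m\notin J$, then its family does not satisfy Lemma~\ref{lem:sigma3}(b) for~$\Theta_m$.

For this purpose $Q_r$ builds a Challenger tuple $\bar B_r$. By the recursion theorem, applied to the whole construction, we may use a computable function $e(r)$ with $\bar B_r=\bar V^m_{e(r)}$. The requirement conducts \emph{trial plays} of $G_m$, recording its moves in $\bar B_r$ and reading Responder's moves from $\bar T_{e(r)}$.

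Let $D_r$ be the union of the sets $I(m,i,e)$ for $i\le r$ and $e\in\Nat$. On every ball in $D_r$, the requirement stops in round~$0$. It also \emph{marks} the first $2^r$ balls to appear in $R_{e(r)}\setminus D_r$. When it marks a ball $x\in I(n,i,e)$, it acts as follows.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that the real play on $x$ has begun. If its first move was $\Pass$, then $Q_r$ stops in trial round~$0$. If it was $\Stop$, then $Q_r$ passes in trial round $0$, and stops in trial round $2$ if that round is reached.
\item If the real play has not begun and $n=m$, then $Q_r$ cancels it, and stops in trial round~$0$.
\item If the real play has not begun and $n\ne m$, then $Q_r$ asks for control and follows the strategy of Lemma~\ref{lem:game}. If control later goes to another requirement, $Q_r$ abandons its trial play on~$x$.
\end{enumerate}
All of these procedures are dovetailed, with opponents' moves processed one at a time.

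\subsection{Verification}

\begin{lemma}\label{lem:in}
If $n\in J$ then $\E^X\models\varphi_n(\bar U)$.
\end{lemma}

\begin{proof}
Fix $i$ with $H(n,i)$ infinite. Every ball in $\bigcup_eI(n,i,e)$ is activated. A requirement $Q_r$ can cancel the real play on such a ball only if it works for $m=n$ and the ball is outside $D_r$, that is, only if $r<i$. So these cancelled balls form a finite set~$E$.

Let $R_e=I(n,i,e)\setminus E$. By Lemma~\ref{lem:read} and the definition of $\bar U$, every $x\in R_e$ is $n$-correct for $(\bar U,\bar V^n_e,\bar A_n)$. Now apply Lemma~\ref{lem:sigma3}.
\end{proof}

\begin{lemma}\label{lem:out}
If $m\notin J$ then $\E^X\not\models\varphi_m(\bar U)$.
\end{lemma}

\begin{proof}
Otherwise, take a family as in Lemma~\ref{lem:sigma3}(b), and let $Q_r$ be the requirement for $m$ and this family. Then $R=R_{e(r)}$ is infinite, and all of its elements are $m$-correct for $(\bar U,\bar B_r,\bar T_{e(r)})$.

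Every ball in $R\cap D_r$ has entry $\{\Stop\}$ in round $0$. So it has colour $4$, and has been activated. The sets $H(m,i)$ for $i\le r$ are finite, so only finitely many balls in $D_r$ are activated. Hence $R\setminus D_r$ is infinite, and $Q_r$ marks $2^r$ balls.

The requirements of smaller index mark at most $2^r-1$ balls altogether. Let $x$ be marked by $Q_r$ and by none of them. Then $Q_r$ never abandons its trial play on~$x$. By Lemma~\ref{lem:read} and $m$-correctness, this play ends, and $x$ has the colour that it produces.

This is impossible in each of the three cases. In case (i), exactly one of the two plays produces colour~$4$. In case (ii), $x$ receives no colour. In case (iii), $Q_r$ controls the real play if it ever begins, and Lemma~\ref{lem:game} applies.
\end{proof}

Lemmas \ref{lem:sigma3}, \ref{lem:in} and \ref{lem:out} prove Theorem~\ref{thm:coding}.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:low2}]
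By Theorem~\ref{thm:iso}, (1) implies (2) and (3), and clearly (2) implies~(4). By Theorem~\ref{thm:coding}, each of (3) and (4) implies that the $\Sigma_3(X)$ sets are the $\Sigma_3(Y)$ sets. Then the $\Delta_3(X)$ sets are the $\Delta_3(Y)$ sets, and so $X''\equiv_T Y''$ by Post's theorem.

For the corollary, take $Y=\emptyset^{(n-1)}$, so that $\E^Y$ is the lattice of $\Sigma_n$ sets.
\end{proof}

\begin{thebibliography}{Ham97}

\bibitem[Cho95]{Cholak}
P.~Cholak, \emph{Automorphisms of the lattice of recursively enumerable sets}, Mem. Amer. Math. Soc. \textbf{113} (1995), no.~541.

\bibitem[CDG24]{CDG}
P.~Cholak, R.~Downey and N.~Greenberg, \emph{Low$_2$ computably enumerable sets have hyperhypersimple supersets}, arXiv preprint, December 2024.

\bibitem[CH00]{CH00}
P.~Cholak and L.~Harrington, \emph{Definable encodings in the computably enumerable sets}, Bull. Symbolic Logic \textbf{6} (2000), 185--196.

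\bibitem[CH02]{CH02}
P.~Cholak and L.~Harrington, \emph{On the definability of the double jump in the computably enumerable sets}, J. Math. Log. \textbf{2} (2002), 261--296.

\bibitem[Fei70]{Feiner}
L.~Feiner, \emph{Hierarchies of Boolean algebras}, J. Symbolic Logic \textbf{35} (1970), 365--374.

\bibitem[Ham93]{Ham93}
J.~T. Hammond, \emph{Nonisomorphism of lattices of recursively enumerable sets}, J. Symbolic Logic \textbf{58} (1993), 1177--1188.

\bibitem[Ham97]{Ham97}
T.~Hammond, \emph{Isomorphism of lattices of recursively enumerable sets}, Trans. Amer. Math. Soc. \textbf{349} (1997), 2699--2719.

\bibitem[HN98]{HN}
L.~Harrington and A.~Nies, \emph{Coding in the partial order of enumerable sets}, Adv. Math. \textbf{133} (1998), 133--162.

\bibitem[HS96]{HS}
L.~Harrington and R.~I. Soare, \emph{The $\Delta^0_3$-automorphism method and noninvariant classes of degrees}, J. Amer. Math. Soc. \textbf{9} (1996), 617--666.

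\bibitem[Lac68]{Lachlan}
A.~H. Lachlan, \emph{On the lattice of recursively enumerable sets}, Trans. Amer. Math. Soc. \textbf{130} (1968), 1--37.

\bibitem[Nie98]{Nies}
A.~Nies, \emph{Coding methods in computability theory and complexity theory}, Habilitationsschrift, 1998, arXiv:1308.6399.

\bibitem[Pos44]{Post}
E.~L. Post, \emph{Recursively enumerable sets of positive integers and their decision problems}, Bull. Amer. Math. Soc. \textbf{50} (1944), 284--316.

\bibitem[Soa74]{Soare74}
R.~I. Soare, \emph{Automorphisms of the lattice of recursively enumerable sets. Part I: Maximal sets}, Ann. of Math. (2) \textbf{100} (1974), 80--120.

\bibitem[Soa87]{Soare}
R.~I. Soare, \emph{Recursively enumerable sets and degrees}, Springer, Berlin, 1987.

\bibitem[Whi42]{Whitman}
P.~M. Whitman, \emph{Free lattices II}, Ann. of Math. (2) \textbf{43} (1942), 104--115.

\end{thebibliography}

\end{document}
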